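\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}

\title[Expanding translates and rational points near manifolds]{Expanding translates near infinity and rational points near manifolds}
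\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the mean height of expanding translates of a submanifold, degenerate or not, in the space of lattices. From this we obtain an asymptotic formula for the number of rational points near an analytic manifold of any dimension, away from a proper analytic subset. For nondegenerate manifolds of given dimension and codimension, the range of validity and the accompanying upper bound are optimal. When the second fundamental form spans the normal space, the formula holds in the whole range conjectured by Huang.

As an application, we prove Beresnevich's conjecture on Jarn\'ik's theorem for manifolds of the latter kind and for all nondegenerate analytic hypersurfaces. We show that the conjecture fails in every codimension $m\geq2$, and we find the correct range when the dimension is large compared with $m$.
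\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $Y$ be a submanifold of a homogeneous space $G/\Gamma$. Margulis \cite{Mar02} proposed to describe the translates $gY$ as $g\to\infty$. He separated two problems: the behaviour of $gY$ near infinity, and its distribution in the compact part. For a nondegenerate analytic submanifold of an expanding horosphere in the space of lattices, Kleinbock and Margulis \cite{KM98} showed that little mass lies near infinity, and Shah \cite{Sha09} proved equidistribution. Shah and Yang \cite{ShY} treated degenerate submanifolds. They found that escape of mass is decided by how well the affine span can be approximated by rational hyperplanes.

Several arithmetic questions need a quantitative answer to the first problem, with the correct exponent. A central one is to estimate the number $N(Q,\delta)$ of rational points of denominator $q\leq Q$ within distance $\delta/q$ of a manifold $\M\subset\R^n$ of dimension $d$ and codimension $m$. The expected size is $\delta^mQ^{d+1}$. Beresnevich \cite{Ber12} proved the expected lower bound for $\delta\gg Q^{-1/m}$ on nondegenerate analytic manifolds. Huang \cite{Hua20} conjectured an asymptotic formula for $\delta\geq Q^{-1/m+\eps}$ under curvature conditions which he left unspecified.

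Sharp upper bounds are known for planar curves \cite{Hux94,VV06} and for hypersurfaces with nonvanishing Gaussian curvature \cite{Hua20}. In higher codimension, Schindler and Yamagishi \cite{SY22} and Srivastava \cite{Sri25} reach and even pass Huang's range, assuming that the Hessian in every normal direction is invertible. Affine subspaces were treated by Huang \cite{Hua24}. For general nondegenerate manifolds, Schindler, Srivastava and Technau \cite{SST23} obtained the expected size in a short range of $\delta$. Very recently the case of nondegenerate curves was settled by Fourier analysis, in $\R^3$ by Chen, Seeger, Srivastava and Technau \cite{CSST26} and in $\R^n$ by Gan, Guo and Oh \cite{GGO26}. For curves the optimal range is shorter than $Q^{-1/m}$; see also \cite{CST26}. The optimal range for nondegenerate manifolds of higher dimension is described as open in \cite[\S1.1]{GGO26}.

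In this paper we determine that range for the class of all nondegenerate analytic manifolds of given dimension and codimension. The method is dynamical, and it covers degenerate manifolds as well.

\subsection{Statement of the main results}
Let $d,m\geq1$ and $n=d+m$. Let $B\subset\R^d$ be a closed cube, let $\f$ be a smooth map from a neighbourhood of $B$ to $\R^m$, and let $\M=\{(x,\f(x)):x\in B\}$. For $v=(p,\ba,\bb)\in\R\times\R^d\times\R^m$ put
\[
F_v(x)=p+\ba\cdot x+\bb\cdot\f(x),\qquad \phi(x)v=(F_v(x),\nabla F_v(x),\bb).
\]
Thus $\phi(x)$ is a unipotent element of $\SL_{n+1}(\R)$. Let
\[
g_t=\diag(e^t,e^{t/2}I_d,I_m).
\]
Up to scalars, $g_t$ is a diagonal flow on the space of unimodular lattices, and $\phi(B)$ lies in its expanding horospherical subgroup. For a lattice $L$, let $\alpha_j(L)$ be the reciprocal of the least covolume of a subgroup of $L$ of rank $j$, with $\alpha_0=1$. We measure the excursions of the translates by
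\[
\alpha_j(x,t)=\alpha_j(g_t\phi(x)\Z^{n+1}),\qquad 0\leq j\leq n+1.
\]

Our bounds involve two invariants. The first is the infimum $\omega$ of the numbers $\omega'\geq0$ such that
\begin{equation}\label{eq:omega}
\sup\nolimits_B|F_v|\gg\norm{v}^{-\omega'},\qquad\forall\, v\in\Z^{n+1}\setminus\{0\}.
\end{equation}
We assume throughout that $\omega<\infty$. If $\M$ lies in no affine hyperplane, then $\omega=0$. Otherwise $\omega$ is the Diophantine exponent of the matrix which parametrizes the affine span of $\M$ in \cite{ShY}.

The second invariant measures flatness. For a linear subspace $V\subset\R^{n+1}$ let
\[
P_V(x)=\max\{|F_v(x)|:v\in V,\ \norm{v}=1\}.
\]
We call $(\kappa_1,\dots,\kappa_m)\in(0,1]^m$ \emph{admissible} if
\begin{equation}\label{eq:good}
\bigl|\{x\in I:P_V(x)<\lambda\sup\nolimits_IP_V\}\bigr|\ll\lambda^{\kappa_j}|I|
\end{equation}
uniformly over $\lambda>0$, cubes $I\subset B$, and subspaces $V$ of dimension $j$, for $1\leq j\leq m$. This is the $(C,\alpha)$-good property of \cite{KM98}, with an exponent that may depend on $\dim V$. Given an admissible tuple, set $\beta_0=0$ and
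\[
\beta_j=\min\Bigl(\kappa_j,\frac{j}{1+\omega}\Bigr)\quad(1\leq j\leq m),\qquad
\beta_j=\frac{j-m+1}{2}\quad(m<j\leq n+1).
\]
Let $(\gamma_j)_{0\leq j\leq n+1}$ be the greatest convex minorant of $(\beta_j)$.

\begin{thm}\label{thm:height}
For every $\eps>0$, every $0\leq j\leq n+1$ and all $t\geq0$,
\[
\int_B\alpha_j(x,t)\,dx\ll_\eps e^{-(\gamma_j-\eps)t}.
\]
\end{thm}

Fix a closed cube $B_0$ in the interior of $B$. For $Q\geq1$ and $0<\delta<1/2$ let
\[
N(Q,\delta)=\#\{(q,\bp)\in\N\times\Z^d: q\leq Q,\ \bp/q\in B_0,\ \dist(q\f(\bp/q),\Z^m)\leq\delta\}.
\]

\begin{thm}\label{thm:count}
Let $(\kappa_j)$ be admissible.
\begin{enumerate}
\item For every $\eps>0$ and $Q^{-1}\leq\delta<1/2$,
\[
N(Q,\delta)\ll_\eps\delta^mQ^{d+1}+Q^{d+\eps}+Q^{d+1+\eps}\sum_{j=1}^m\delta^{m-j}(\delta/Q)^{\beta_j}.
\]
\item Let $1/\tau_0$ be the largest of $m$, $\omega$ and the numbers $j/\kappa_j-1$, $1\leq j\leq m$. For every $0<\tau<\tau_0$ there is $c>0$ such that
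\begin{equation}\label{eq:asymp}
N(Q,\delta)=\frac{2^m|B_0|}{d+1}\,\delta^mQ^{d+1}\bigl(1+O(Q^{-c})\bigr),\qquad Q^{-\tau}\leq\delta<1/2.
\end{equation}
\end{enumerate}
\end{thm}

To make this explicit, let $E_k(x)\subset\R^m$ be the span of the partial derivatives of $\f$ at $x$ of orders $2,\dots,k$. Let $E$ be the span of all $E_2(x)$, $x\in B$. Then $m_0=\dim E$ is the codimension of $\M$ in its affine span. We call $x$ \emph{regular} if
\[
\dim E_k(x)\geq\min(k-1,m_0),\qquad\forall\,k\geq2.
\]
If $\f$ is analytic, then every point outside a proper analytic subset is regular (Lemma~\ref{lem:analytic}). Put
\[
D_m=m+\lfloor m^2/4\rfloor.
\]

\begin{thm}\label{thm:regular}
Suppose that every point of $B$ is regular. Then \eqref{eq:asymp} holds for all $\tau<1/\max(D_m,\omega)$. If moreover $\M$ lies in no affine hyperplane, then for all $0<\delta<1/2$,
\begin{equation}\label{eq:sharp}
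N(Q,\delta)\ll_\eps\delta^mQ^{d+1}+Q^{d+\eps}\sum_{k=0}^m\delta^{k^2/(k+1)}Q^{k/(k+1)}.
\end{equation}
\end{thm}

For $d=1$ the bound \eqref{eq:sharp} is the theorem of \cite{CSST26,GGO26}, of which we get a new proof. For every $d$ and $m$ it is attained, up to a factor $Q^\eps$, by the cylinder
\begin{equation}\label{eq:cyl}
\cC=\{(x,y,x^2,\dots,x^{m+1}):x\in\R,\ y\in\R^{d-1}\},
\end{equation}
with $B_0=[-1,2]^d$. Indeed, for $d=1$ this is \cite[Proposition~1.3]{GGO26}. By \eqref{eq:sharp} for $d=1$, most of those points have $q\geq Q^{1-\eps}$, and each lifts to $\asymp q^{d-1}$ points near $\cC$. Comparing the term $k=\lceil m/2\rceil$ with the main term shows that $1/D_m$ is optimal too.

We say that $\M$ is \emph{$2$-nondegenerate} at $x$ if $E_2(x)=\R^m$. This means that the second fundamental form spans the normal space. It is a generic condition when $m\leq d(d+1)/2$, and for a hypersurface it says only that the Hessian is not zero. It turns out to be enough for Huang's conjecture.

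\begin{thm}\label{thm:two}
Suppose that $\M$ is $2$-nondegenerate at every point of $B$. Then \eqref{eq:asymp} holds for all $\tau<1/m$, and for all $0<\delta<1/2$,
\[
N(Q,\delta)\ll_\eps\delta^mQ^{d+1}+Q^{d+\eps}.
\]
\end{thm}

The example $\f(x)=x_1(x_1,\dots,x_m)$, $m\leq d$, contains the rational subspace $x_1=0$. So the term $Q^d$ is needed.

The lattices $g_t\phi(x)\Z^{n+1}$ and their duals go back to \cite{BKM01,Ber12,BY23}, where they are studied by quantitative non-divergence. We use instead a system of integral inequalities of the kind invented by Eskin, Margulis and Mozes \cite{EMM98}. The difficulty is that a subspace which is tangent to $\M$ to high order is not expanded on average over cubes of the natural size $e^{-t/2}$. The new point is to average each subspace over its own cube, the largest on which it stays tangent, and to compare different subspaces only pointwise. No exponent is lost in this way.

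\subsection{An application to Jarn\'ik's theorem on manifolds}
For $\psi:\N\to(0,\infty)$, let $\cS(\psi)$ be the set of $y\in\R^n$ such that $\dist(qy,\Z^n)<\psi(q)$ for infinitely many $q\in\N$. Write $\cS(\tau)$ when $\psi(q)=q^{-\tau}$. Beresnevich, Lee, Vaughan and Velani \cite{BLVV17} proved that every $C^2$ submanifold of codimension $m$ satisfies
\begin{equation}\label{eq:lower}
\dim(\cS(\tau)\cap\M)\geq\frac{n+1}{\tau+1}-m,\qquad\frac1n\leq\tau<\frac1m,
\end{equation}
where $\dim$ is Hausdorff dimension. For nondegenerate analytic manifolds this goes back to Beresnevich \cite{Ber12}. He conjectured \cite[\S8]{Ber12} that on such manifolds, for monotonic $\psi$ and $md/(m+1)<s<d$,
\begin{equation}\label{eq:jarnik}
\sum_{q\geq1}q^n\Bigl(\frac{\psi(q)}{q}\Bigr)^{s+m}<\infty\quad\Longrightarrow\quad\mathcal H^s(\cS(\psi)\cap\M)=0.
\end{equation}
This would give equality in \eqref{eq:lower}. Beresnevich and L.~Yang \cite{BY23} proved \eqref{eq:jarnik} for $s=d$ and for $s$ close to $d$, and asked for the largest range of $\tau$ in which equality holds.

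\begin{thm}\label{thm:jarnik}
Let $\M\subset\R^n$ be a connected real-analytic submanifold of dimension $d$ and codimension $m$, whose affine span has exponent $\omega<\infty$. Put $\tau_*=1/m$ if $\M$ is $2$-nondegenerate at some point, and $\tau_*=1/\max(D_m,\omega)$ otherwise. Then \eqref{eq:jarnik} holds for every non-increasing $\psi$ whenever
\[
\frac{n+1}{\tau_*+1}-m<s\leq d.
\]
In particular, equality holds in \eqref{eq:lower} for $1/n\leq\tau<\tau_*$.
\end{thm}

So the conjecture is true for $2$-nondegenerate manifolds, and hence for every connected analytic hypersurface which does not lie in a hyperplane. In general it is false.

\begin{thm}\label{thm:counter}
Let $m\geq2$ and $d\geq m+2$. The nondegenerate manifold $\cC$ of \eqref{eq:cyl} satisfies
\[
\dim(\cS(\tau)\cap\cC)>\frac{n+1}{\tau+1}-m\qquad\text{for}\quad\max\Bigl(\frac1{D_m},\frac2{n-1}\Bigr)<\tau<\frac1m.
\]
\end{thm}

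The smallest case is a fourfold in $\R^6$, with $2/5<\tau<1/2$. Together, Theorems~\ref{thm:jarnik} and \ref{thm:counter} show that for $m\geq2$ and $n\geq2D_m+1$ the dimension formula holds on all nondegenerate analytic manifolds up to exactly $\tau=1/D_m$. We do not determine the threshold when $m\geq2$ and $n\leq2D_m$.

\subsection{Notation}
Cubes have sides parallel to the axes. We write $\norm{\cdot}$ for the Euclidean norm, also on exterior powers. The symbol $|\cdot|$ denotes the supremum norm of a vector and the Lebesgue measure of a set, and $\dist$ refers to the supremum norm. The constants in $\ll$, $\asymp$ and $O(\cdot)$ may depend on $\f$, $B$, $B_0$ and the fixed exponents. They do not depend on points, times or subspaces. For a rational subspace $V$, let $w_V$ be the exterior product of a basis of $V\cap\Z^{n+1}$.

\section{Expansion in exterior representations}\label{sec:expansion}

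The $\gamma_j$ depend continuously on $\omega$. So in proving Theorem~\ref{thm:height} we may increase $\omega$ slightly and assume that \eqref{eq:omega} holds with $\omega'=\omega$.

For $w\in\bigwedge^j\R^{n+1}$ put $\norm{w}_{x,t}=\norm{g_t\phi(x)w}$. Then
\[
\alpha_j(x,t)=\max\{\norm{w_V}_{x,t}^{-1}:V\text{ rational},\ \dim V=j\}.
\]
The \emph{dyadic cubes} are those obtained from $B$ by repeated bisection. For $t\geq0$, let $I_t(x)$ be a dyadic cube containing $x$, of the first generation whose diameter is at most $e^{-t/2}$. Its side is $\asymp e^{-t/2}$. By Taylor's formula,
\[
|F_v(y)|\ll|F_v(x)|+|y-x||\nabla F_v(x)|+|y-x|^2|\bb|,\qquad
|\nabla F_v(y)|\ll|\nabla F_v(x)|+|y-x||\bb|.
\]
Hence, in every exterior power,
\begin{equation}\label{eq:compare}
\norm{w}_{y,t}\asymp\norm{w}_{x,t},\qquad\forall\,y\in I_t(x).
\end{equation}

\begin{lem}\label{lem:integral}
Let $0<\kappa\leq1$, and let $X\geq0$ be a measurable function on a cube $I$ with $|\{X<\lambda\}|\ll\lambda^\kappa|I|$ for all $\lambda>0$. Then for $h\geq0$,
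\[
\int_I\min(1,e^{-h}/X)\ll(1+h)e^{-\kappa h}|I|.
\]
\end{lem}

\begin{proof}
Each of the sets $\{X<e^{-h}\}$, $\{X\geq1\}$ and $\{e^{-i-1}\leq X<e^{-i}\}$, for integers $0\leq i\leq h$, contributes $O(e^{-\kappa h}|I|)$.
\end{proof}

\begin{prop}\label{prop:expansion}
Let $V$ be a rational subspace of dimension $1\leq j\leq n$, and let $w=w_V$. For any $x\in B$ and $t,h\geq0$, at least one of the following holds:
\begin{enumerate}
\item $\norm{w}_{x,t+h}\gg e^{\beta_jh}\norm{w}_{x,t}$.
\item $\norm{w}_{x,t}\gg e^{\beta_jt}$.
\item There is a dyadic cube $I\supset I_t(x)$ such that $\norm{w}_{y,t}\asymp\norm{w}_{x,t}$ for all $y\in I$, and
\[
\int_I\norm{w}_{y,t+h}^{-1}\,dy\ll(1+h)e^{-\beta_jh}\int_I\norm{w}_{y,t}^{-1}\,dy.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Number the coordinates of $\R^{n+1}$ from $0$ to $n$. Give weight $1$ to the index $0$, weight $1/2$ to the \emph{tangent} indices $1,\dots,d$, and weight $0$ to the \emph{normal} indices $d+1,\dots,n$. For a set $S$ of $j$ indices, let $\nu(S)$ be its total weight, and let $w_S(y)$ be the corresponding coordinate of $\phi(y)w$. Then
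\[
\norm{w}_{y,t}^2=\sum_Se^{2\nu(S)t}w_S(y)^2.
\]
The coordinates of weight $0$ are coordinates of $w$ itself. Let $W$ be the largest of their absolute values, with $W=0$ if $j>m$. Let $K$ be a large constant, to be fixed in Case 1.

\medskip
\noindent\emph{Case 1: $\norm{w}_{x,t}>KW$.}
Choose $S$ maximizing $e^{\nu(S)t}|w_S(x)|$. This maximum is $\asymp\norm{w}_{x,t}$, so $\nu(S)>0$ if $K$ is large. The least positive weight is $\mu=\frac12\max(1,j-m)$, and $\beta_j\leq\mu+\frac12$. If $\nu(S)\geq\mu+\frac12$, then (1) holds.

Suppose that $\nu(S)=\mu$. Then $S=\{i\}\cup S'$, where $i$ is a tangent index and $0\notin S'$. If $j\leq m$, then $S'$ consists of normal indices. If $j>m$, then $S'$ contains all the normal indices. Let $S_0=\{0\}\cup S'$, which has weight $\mu+\frac12$.

The coordinates of $\phi(y)w$ are minors formed from the rows of $\phi(y)$. The derivative $\partial_i$ of row $0$ is row $i$, any derivative of a tangent row is a bounded combination of normal rows, and the normal rows are constant. Therefore
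\[
\partial_iw_{S_0}=\pm w_S,\qquad|\nabla w_S|\ll W.
\]
Let $I=I_t(x)$. If $j>m$, then $w_S$ is constant. If $j\leq m$, then $|w_S(x)|\gg Ke^{-t/2}W$, while $w_S$ varies by $O(e^{-t/2}W)$ on $I$. So we can fix $K$ such that $|w_S(y)|\geq|w_S(x)|/2$ on $I$ in both cases.

Put $X(y)=e^{t/2}|w_{S_0}(y)/w_S(x)|$. Integrating along the $i$-th direction first, we get $|\{y\in I:X(y)<\lambda\}|\ll\lambda|I|$. The coordinates $S$ and $S_0$ give
\[
\norm{w}_{y,t+h}\gg e^{\mu h}\norm{w}_{x,t}\max\bigl(1,e^{h/2}X(y)\bigr),\qquad y\in I.
\]
Now (3) follows from \eqref{eq:compare} and Lemma~\ref{lem:integral}, applied with $\kappa=1$ and $h/2$ in place of $h$.

\medskip
\noindent\emph{Case 2: $\norm{w}_{x,t}\leq KW$.}
Then $j\leq m$ and $\norm{w}_{x,t}\ll\norm{w}$. For $y\in B$ and $t'\geq0$, let $M(y,t')$ be the operator norm of the restriction of $g_{t'}\phi(y)$ to $V$. All singular values of this restriction are $\gg1$, and their product is $\norm{w}_{y,t'}/\norm{w}$. Hence
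\begin{equation}\label{eq:singular}
\max\bigl(1,e^{t'}P_V(y)\bigr)\ll M(y,t')\ll\frac{\norm{w}_{y,t'}}{\norm{w}}\leq M(y,t')^j.
\end{equation}
By \eqref{eq:compare} and \eqref{eq:singular}, there is a constant $K'$ such that $P_V\leq K'e^{-t}$ on $I_t(x)$. Let $I$ be the largest dyadic cube containing $I_t(x)$ on which this inequality holds.

Let $v\in V$ be a unit vector. Then $|F_v|\leq K'e^{-t}$ on $I$, the second derivatives of $F_v$ are $O(1)$, and the side of $I$ is $\gg e^{-t/2}$. Taylor's formula along coordinate segments of length $\asymp e^{-t/2}$ gives $|\nabla F_v|\ll e^{-t/2}$ on $I$. Thus $M(y,t)\ll1$ on $I$, and by \eqref{eq:singular},
\begin{equation}\label{eq:flat}
\norm{w}_{y,t}\asymp\norm{w},\qquad\forall\,y\in I.
\end{equation}

Suppose that $I=B$. By Minkowski's theorem, $V$ contains a nonzero integer vector $v$ with $\norm{v}\ll\norm{w}^{1/j}$. By \eqref{eq:omega}, $\norm{v}^{-\omega}\ll e^{-t}\norm{v}$. So $\norm{w}\gg e^{jt/(1+\omega)}\geq e^{\beta_jt}$, and (2) holds.

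Otherwise let $\hat I$ be the parent of $I$, and put $X=P_V/\sup_{\hat I}P_V$. Since $\sup_{\hat I}P_V>K'e^{-t}$, \eqref{eq:singular} gives
\[
\norm{w}_{y,t+h}\gg\norm{w}\max\bigl(1,e^hX(y)\bigr),\qquad y\in\hat I.
\]
By \eqref{eq:good} and Lemma~\ref{lem:integral},
\[
\int_I\norm{w}_{y,t+h}^{-1}\,dy\ll(1+h)e^{-\kappa_jh}\,|\hat I|\,\norm{w}^{-1}.
\]
As $|\hat I|=2^d|I|$ and $\beta_j\leq\kappa_j$, this and \eqref{eq:flat} give (3).
\end{proof}

\section{Behaviour of the translates near infinity}

Write $A_j(t)=\int_B\alpha_j(x,t)\,dx$. We use the following standard inequality \cite[Lemma~5.6]{EMM98}: for rational subspaces $V$ and $V'$,
\begin{equation}\label{eq:submod}
\norm{w_{V\cap V'}}_{x,t}\,\norm{w_{V+V'}}_{x,t}\leq\norm{w_V}_{x,t}\,\norm{w_{V'}}_{x,t}.
\end{equation}
In this section $i$ ranges over $1\leq i\leq\min(j,n+1-j)$.

\begin{prop}\label{prop:system}
For $1\leq j\leq n$, $t\geq1$ and $0\leq h\leq t$,
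\[
A_j(t+h)\ll t^2e^{-\beta_jh}A_j(t)+e^{-\beta_jt}+\sum_i\sqrt{A_{j-i}(t)A_{j+i}(t)}.
\]
\end{prop}

\begin{proof}
For each $x\in B$ choose a subspace $V(x)$ which realizes $\alpha_j(x,t+h)$, and apply Proposition~\ref{prop:expansion} to it. If (1) holds, then $\alpha_j(x,t+h)\ll e^{-\beta_jh}\alpha_j(x,t)$. If (2) holds, then $\alpha_j(x,t+h)\ll e^{-\beta_jt}$, because $\norm{w}_{x,t}$ is non-decreasing in $t$. To each remaining point we attach a cube given by (3). These cubes belong to $O(t)$ generations.

For each cube $I$ that occurs, consider the subspaces $V(x)$ of the points $x$ to which $I$ is attached. Let $V_I$ be one of them for which $\norm{w_V}_{x_I,t}$ is least, where $x_I$ is the centre of $I$. Suppose that $I$ is attached to $x$ and $V(x)\neq V_I$. The norms of both subspaces at time $t$ are constant on $I$ up to bounded factors, so $\norm{w_{V_I}}_{x,t}\ll\norm{w_{V(x)}}_{x,t}$. By \eqref{eq:submod}, with $i=j-\dim(V(x)\cap V_I)$,
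\[
\alpha_j(x,t+h)^2\leq\norm{w_{V(x)}}_{x,t}^{-2}\ll\norm{w_{V(x)}}_{x,t}^{-1}\norm{w_{V_I}}_{x,t}^{-1}\leq\alpha_{j-i}(x,t)\,\alpha_{j+i}(x,t).
\]
We conclude that for every $x\in B$,
\begin{multline*}
\alpha_j(x,t+h)\ll e^{-\beta_jh}\alpha_j(x,t)+e^{-\beta_jt}\\
+\sum_i\sqrt{\alpha_{j-i}(x,t)\alpha_{j+i}(x,t)}+\sum_I\mathbf 1_I(x)\,\norm{w_{V_I}}_{x,t+h}^{-1}.
\end{multline*}
Integrate over $B$. By (3), the term indexed by $I$ contributes
\[
\ll(1+h)e^{-\beta_jh}\int_I\alpha_j(y,t)\,dy.
\]
Cubes of the same generation have disjoint interiors, so the last sum contributes $O(t^2e^{-\beta_jh}A_j(t))$. For the sum over $i$ we use the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
We have $e^{-(1+d/2)t}\ll\alpha_j(x,t)\ll1$. So the numbers
\[
\Theta_j=\limsup_{t\to\infty}t^{-1}\log A_j(t)
\]
are finite, and we must show that $\Theta_j\leq-\gamma_j$. This holds for $j=0$ and for $j=n+1$, since $\det g_t=e^{\beta_{n+1}t}$.

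Let $1\leq j\leq n$ and $0<\eta<1$. Proposition~\ref{prop:system} with $h=\eta t$ gives
\[
(1+\eta)\Theta_j\leq\max\Bigl(\Theta_j-\eta\beta_j,\ -\beta_j,\ \max_i\frac{\Theta_{j-i}+\Theta_{j+i}}2\Bigr).
\]
If $\Theta_j>-\beta_j$, then for small $\eta$ the first two entries are smaller than the left side. Letting $\eta\to0$, we obtain
\begin{equation}\label{eq:maxprinciple}
\Theta_j\leq-\beta_j\qquad\text{or}\qquad2\Theta_j\leq\Theta_{j-i}+\Theta_{j+i}\ \text{ for some }i.
\end{equation}
Suppose that $u_j=\Theta_j+\gamma_j$ has a positive maximum, and let $j$ be the least index attaining it. Then $1\leq j\leq n$ and $\Theta_j>-\gamma_j\geq-\beta_j$. By \eqref{eq:maxprinciple} and the convexity of $(\gamma_j)$, we get $2u_j\leq u_{j-i}+u_{j+i}$ for some $i$. This is impossible, as $u_{j-i}<u_j$ and $u_{j+i}\leq u_j$.
\end{proof}

\section{Interpretation of the curvature conditions}

In this section we find admissible exponents. We write $\nabla^iG$ for the tensor of the derivatives of $G$ of order $i$.

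\begin{lem}\label{lem:sublevel}
Let $k\geq1$. Let $G$ be a function on $[0,1]^d$ whose derivatives of order at most $k+1$ are $O(1)$, and such that $\max_{0\leq i\leq k}\norm{\nabla^iG(y)}\gg1$ at every point $y$. Then $|\{|G|<\lambda\}|\ll\lambda^{1/k}$.
\end{lem}

\begin{proof}
We may assume that $\lambda$ is small. Choose finitely many unit vectors $e$ such that, for each $i\leq k$, the operators $\partial_e^i$ span all derivatives of order $i$. The cube splits into $O(1)$ subcubes, on each of which $|\partial_e^iG|\gg1$ for some fixed $e$ and $0\leq i\leq k$. If $i=0$, the subcube misses the sublevel set. If $i\geq1$, van der Corput's sublevel estimate shows that this set has length $O(\lambda^{1/i})$ on each segment parallel to $e$. Apply Fubini's theorem.
\end{proof}

\begin{prop}\label{prop:admissible}
\leavevmode
\begin{enumerate}
\item If every point of $B$ is regular, then $\kappa_j=1/(m+2-j)$ is admissible.
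\item If $\M$ is $2$-nondegenerate at every point of $B$, then $(1/2,\kappa,\dots,\kappa)$ is admissible for every $0<\kappa<1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\dim V=j$ and $\sigma=\sup_BP_V$. Then $\sigma\ll1$, and we may assume that $\sigma>0$. Below, $v$ ranges over the unit vectors of $V$. The functions $F_v$ lie in a fixed finite-dimensional space, so their derivatives of any fixed order are $O(\sigma)$ on $B$.

\emph{Step 1.} Suppose that for some $k\geq1$,
\begin{equation}\label{eq:jet}
\max_v\max_{0\leq i\leq k}\norm{\nabla^iF_v(x)}\gg\sigma,\qquad\forall\,x\in B.
\end{equation}
We show that \eqref{eq:good} holds with exponent $1/k$. Let $I=x_0+[0,r]^d\subset B$, with $r$ less than a small constant. Put
\[
J=\max_v\max_{0\leq i\leq k}r^i\norm{\nabla^iF_v(x_0)}.
\]
Then $J\gg r^k\sigma$, and Taylor's formula gives $\sup_IP_V\ll J$. Choose $v$ attaining $J$, and let $G(y)=F_v(x_0+ry)/J$. This function is within $O(r)$, in the $C^{k+1}$ norm, of a polynomial of degree at most $k$ and of norm $\asymp1$. So Lemma~\ref{lem:sublevel} applies to $G$. Since $P_V\geq|F_v|$, we obtain \eqref{eq:good} for $I$.

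We also obtain $\sup_IP_V\gg r^k\sigma$. Thus $\sup_IP_V\asymp\sigma$ when $r\asymp1$, and \eqref{eq:good} for larger cubes follows by subdivision.

\emph{Step 2.} We prove (1). Let $k=m+2-j$. For $u=(p,\ba,\bb)\in\R^{n+1}$, the $k$-jet of $F_u$ at $x$ vanishes exactly when $F_u(x)=0$, $\nabla F_u(x)=0$ and $\bb\perp E_k(x)$.

If $k-1\leq m_0$, these $u$ form a space of dimension at most $m-k+1=j-1$, which cannot contain $V$. By the compactness of $B$ and of the Grassmannian, the left side of \eqref{eq:jet} is $\gg1$. If $k-1>m_0$, then $E_k(x)=E$, and the vanishing of the jet forces $F_u\equiv0$. By the compactness of $B$, the $k$-jet of any $F_u$ has norm $\gg\sup_B|F_u|$. In both cases \eqref{eq:jet} holds.

\emph{Step 3.} We prove (2). Now the $2$-jet of $F_u$ has norm $\asymp\norm{u}$ at every point. So $\sigma\asymp1$, and Step 1 applies with $k=2$. This settles $j=1$. Let $j\geq2$. As before it suffices to consider small cubes $I$. Keep the notation of Step 1, and let $K$ be a large constant.

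If $J\geq Kr^2$, then $G$ is within $O(1/K)$, in the $C^2$ norm, of an affine function of norm $\asymp1$. Lemma~\ref{lem:sublevel} then gives the exponent $1$.

Suppose that $J<Kr^2$. Then the $1$-jet of every $F_v$ at $x_0$ is $O(r)$, so $\norm{\nabla^2F_v(x_0)}\asymp1$ for all $v$. Every two-dimensional space of symmetric matrices contains a matrix of rank at least two, because the sum of two independent symmetric matrices of rank one has rank two. By compactness, we can choose $v$ such that $\nabla^2F_v(x_0)$ has two eigenvalues of modulus $\gg1$. Let $g$ be the restriction of $F_v(x_0+ry)/r^2$ to the intersection of $[0,1]^d$ with any plane parallel to the two eigenvectors. Its Hessian is within $O(r)$ of a constant matrix with bounded inverse. Hence $\norm{\nabla g(y)-\nabla g(y')}\asymp\norm{y-y'}$, and the set $\{\norm{\nabla g}\leq\rho\}$ has diameter $O(\rho)$.

It follows that $\{\rho/2<\norm{\nabla g}\leq\rho\}$ is covered by $O(1)$ convex sets of diameter $O(\rho)$, on each of which a fixed directional derivative of $g$ has modulus $\gg\rho$. The part of this set where $|g|<\lambda$ therefore has area $O(\lambda)$. The set $\{\norm{\nabla g}\leq\lambda^{1/2}\}$ also has area $O(\lambda)$. Sum over dyadic $\rho$ between $\lambda^{1/2}$ and $O(1)$, and apply Fubini's theorem. Since $\sup_IP_V\ll r^2$, the left side of \eqref{eq:good} is $O(\lambda\log(2/\lambda)|I|)$ for $\lambda\leq1$.
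\end{proof}

\begin{lem}\label{lem:analytic}
If $\f$ is real-analytic, then the points which are not regular lie in a proper analytic subset.
\end{lem}

\begin{proof}
Let $e_k$ be the maximum of $\dim E_k(x)$, and let $e_1=0$. Each maximum is attained outside a proper analytic subset. Suppose that $e_{k+1}=e_k$. Where both maxima are attained we have $E_{k+1}(x)=E_k(x)$. So the derivatives of the vectors spanning $E_k(x)$ lie in $E_k(x)$, and this space is locally constant. By analyticity it contains $E_2(y)$ for all $y$, whence $e_k=m_0$. Thus $e_k$ increases strictly until it reaches $m_0$.
\end{proof}

\section{Counting rational points}

We need one fact from the geometry of numbers. Let $L^*$ denote the dual of a lattice $L\subset\R^{n+1}$.

\begin{lem}\label{lem:lattice}
If $K$ is a convex subset of a fixed ball, then
\[
\bigl|\covol(L)\,\#(L\cap K)-\vol K\bigr|\ll\sum_{j=1}^{n+1}\alpha_j(L^*).
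\]
\end{lem}

\begin{proof}
By Mahler's transference theorem \cite{Cas59}, the Voronoi cells of $L$ have diameter $O(\alpha_1(L^*))$. If $\alpha_1(L^*)\leq1$, the cells meeting $\partial K$ have total volume $O(\alpha_1(L^*))$, and we are done. Otherwise we use the bound $\#(L\cap K)\ll\max_{0\leq i\leq n+1}\alpha_i(L)$ of \cite[Lemma~3.1]{EMM98}, together with the identity $\covol(L)\,\alpha_i(L)=\alpha_{n+1-i}(L^*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We may assume that $Q$ is large and $Q^{-1}\leq\delta<1/2$. Define $t$ by $e^t=Q/\delta$, so that $Q\leq e^t\leq Q^2$. Let $L(x)$ be the dual of $\delta g_t\phi(x)\Z^{n+1}$. For $(q,\bp,\br)\in\Z\times\Z^d\times\Z^m$ and $v=(p,\ba,\bb)$ we have
\[
pq+\ba\cdot\bp+\bb\cdot\br=qF_v(x)+\nabla F_v(x)\cdot(\bp-qx)+\bb\cdot\bigl(\br-q\f(x)-\f'(x)(\bp-qx)\bigr).
\]
Hence $L(x)$ consists of the vectors
\[
\Bigl(\frac qQ,\ \frac{\bp-qx}{Qe^{-t/2}},\ \frac{\br-q\f(x)-\f'(x)(\bp-qx)}{\delta}\Bigr),
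\]
and its covolume is the reciprocal of $\delta^mQ^{d+1}e^{-dt/2}$.

Let $0<\eta\leq1$ and $\rho=\eta e^{-t/2}$. Let $B_0^+$ and $B_0^-$ be the cubes obtained by enlarging and shrinking $B_0$ by $\rho$. For $x\in B_0^+$, let $\mathcal N(x)$ be the number of $(q,\bp,\br)$ with
\[
1\leq q\leq Q,\qquad|\bp/q-x|\leq\rho,\qquad|q\f(\bp/q)-\br|\leq\delta.
\]
As $\delta<1/2$, the vector $\br$ is determined by $(q,\bp)$. Therefore
\begin{equation}\label{eq:sandwich}
\int_{B_0^-}\mathcal N(x)\,dx\leq(2\rho)^dN(Q,\delta)\leq\int_{B_0^+}\mathcal N(x)\,dx.
\end{equation}
When $|\bp/q-x|\leq\rho$, we have $q\f(\bp/q)=q\f(x)+\f'(x)(\bp-qx)+O(\eta^2\delta)$. So, for a suitable constant $C$, the number $\mathcal N(x)$ lies between the numbers of points of $L(x)$ in the two convex sets
\[
\{(u_0,u_1,u_2)\in\R\times\R^d\times\R^m:0<u_0\leq1,\ |u_1|\leq\eta u_0,\ |u_2|\leq1\pm C\eta^2\}.
\]
Both have volume $2^n\eta^d(1+O(\eta^2))/(d+1)$, and $\alpha_j(L(x)^*)=\delta^{-j}\alpha_j(x,t)$. Lemma~\ref{lem:lattice} and \eqref{eq:sandwich} give
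\begin{equation}\label{eq:basic}
N(Q,\delta)=\frac{2^m|B_0|}{d+1}\,\delta^mQ^{d+1}\bigl(1+O(\eta^2+e^{-t/2}+\eta^{-d}\cE)\bigr),\qquad\cE=\sum_{j=1}^{n+1}\delta^{-j}A_j(t).
\end{equation}

Put $X=\max_{1\leq j\leq n+1}\delta^{-j}e^{-\beta_jt}$. Each point $(j,\gamma_j)$ is a convex combination of two points $(a,\beta_a)$ and $(b,\beta_b)$ with $a\leq j\leq b$. For $j\geq1$ it follows that $\delta^{-j}e^{-\gamma_jt}$ is at most $X$ if $a\geq1$, and at most $X^{j/b}$ if $a=0$. By Theorem~\ref{thm:height},
\begin{equation}\label{eq:E}
\cE\ll_\eps e^{\eps t}\max\bigl(X,X^{1/(n+1)}\bigr)\leq1+e^{(n+1)\eps t}X.
\end{equation}

For (1), take $\eta=1$ and rename $\eps$. The indices $j\leq m$ in $X$ give the sum in the statement. For $j>m$ we have
\[
\delta^mQ^{d+1}\cdot\delta^{-j}e^{-\beta_jt}=Q^d(\delta Q)^{-(j-m-1)/2}\leq Q^d.
\]

For (2), put $\theta_0=\tau_0/(1+\tau_0)$ and $\theta=\tau/(1+\tau)$. By the definition of $\tau_0$ we have $\beta_j\geq j\theta_0$ for $j\leq m$. The same holds for $j>m$, since then $\beta_j\geq j/(m+1)$. The inequality $\delta\geq Q^{-\tau}$ means that $\delta^{-1}\leq e^{\theta t}$. So $X\leq e^{-(\theta_0-\theta)t}$, and the first bound in \eqref{eq:E} gives $\cE\ll Q^{-c'}$ for some $c'>0$. Take $\eta=Q^{-c'/(d+2)}$ in \eqref{eq:basic}.
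\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Take $\kappa_j=1/(m+2-j)$. The maximum of $j(m+2-j)-1$ over $1\leq j\leq m$ is $\lfloor(m+2)^2/4\rfloor-1=D_m$, and $D_m\geq m$. This gives the asymptotic formula. If $\M$ lies in no hyperplane, then $\beta_j=\kappa_j$ for $j\leq m$, and with $k=m+1-j$,
\[
Q^{d+1}\delta^{m-j}(\delta/Q)^{\beta_j}=Q^d\,\delta^{k^2/(k+1)}Q^{k/(k+1)}.
\]
So \eqref{eq:sharp} holds for $\delta\geq Q^{-1}$. At $\delta=Q^{-1}$ its right side is $O(Q^{d+\eps})$. Smaller $\delta$ follow by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Here $\omega=0$. Use Proposition~\ref{prop:admissible}(2) with $\kappa$ close to $1$, which gives $\tau_0=1/m$. In Theorem~\ref{thm:count}(1), the terms with $j\geq2$ are $O(Q^{d+1-\kappa+\eps})$. The term with $j=1$ is
\[
\bigl(\delta^mQ^{d+1}\cdot\delta^{m-1}Q^{d+2\eps}\bigr)^{1/2}\leq\delta^mQ^{d+1}+Q^{d+2\eps}.
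\]
The case $\delta<Q^{-1}$ again follows by monotonicity.
\end{proof}

\section{Sharp conditions for Jarn\'ik's theorem}

\subsection{Proof of Theorem~\ref{thm:jarnik}}
Suppose that the series in \eqref{eq:jarnik} converges. Choose $0<\tau<\tau_*$ with $s>(n+1)/(\tau+1)-m$. Replacing $\psi(q)$ by $\max(\psi(q),q^{-\tau})$ keeps the series convergent, so we may assume that $\psi(q)\geq q^{-\tau}$. Let $Q$ run over the powers of $2$. By monotonicity,
\begin{equation}\label{eq:condensed}
\sum_Q\psi(Q)^mQ^{d+1}\Bigl(\frac{\psi(Q)}Q\Bigr)^s<\infty.
\end{equation}
In particular $\psi(Q)\to0$, as $s\leq d$.

After permuting coordinates, $\M$ is locally the graph of an analytic map $\f$, and each piece has the same affine span as $\M$. Let $Z$ be the set of parameters which are not $2$-nondegenerate, if $\M$ is $2$-nondegenerate somewhere. Otherwise let $Z$ be the set of parameters which are not regular. By analyticity and Lemma~\ref{lem:analytic}, $Z$ lies in a proper analytic subset, and hence in a countable union of compact pieces of smooth hypersurfaces.

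Suppose that $\dist(q(x,\f(x)),\Z^n)<\psi(q)$ with $Q\leq q<2Q$. Then for some $\bp\in\Z^d$,
\[
|x-\bp/q|<\psi(Q)/Q,\qquad\dist(q\f(\bp/q),\Z^m)\ll\psi(Q).
\]
Each point outside $Z$ lies in the interior of a cube $B_0$ to which Theorem~\ref{thm:regular} or Theorem~\ref{thm:two} applies. There the number of such $(q,\bp)$ is $O(\psi(Q)^mQ^{d+1})$. For $x$ on a compact piece of a hypersurface, the number of such $(q,\bp)$ is trivially $O(Q^d)$. This is again $O(\psi(Q)^mQ^{d+1})$, because $\tau<1/m$. In both cases the points $x$ are covered by $O(\psi(Q)^mQ^{d+1})$ cubes of side $2\psi(Q)/Q$. By \eqref{eq:condensed}, those covered for infinitely many $Q$ have $\mathcal H^s$ measure zero. This proves \eqref{eq:jarnik}, and the last assertion follows from \eqref{eq:lower}.\qed

\subsection{Failure of the dimension formula}
Rational points accumulate near the osculating spaces of $\cC$ at its rational points. They do so in thin slabs, which costs one dimension. If $d$ is large, this loss does not affect the Hausdorff dimension. The construction below adapts the proof of the mass transference principle \cite{BV06}, and the use of Minkowski's theorem in \cite{BLVV17}, to measures on slabs.

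\begin{prop}\label{prop:cyl}
Let $d\geq2$, $1\leq k\leq m$ and $0<\tau<1/k$. Put $\zeta=k(1-k\tau)/(k+1)$. Then
\[
\dim(\cS(\tau)\cap\cC)\geq\min\Bigl(d-1,\frac{d+\zeta}{1+\tau}\Bigr).
\]
\end{prop}

\begin{proof}
Write $z=(x,y)\in\R\times\R^{d-1}$, and let $\Phi(z)$ be the corresponding point of $\cC$. Balls are taken in the supremum norm. Fix a positive $s$ smaller than the stated minimum.

\emph{Step 1.} Let $J$ be a closed ball of radius $R\leq1$. We construct finitely many disjoint closed balls $J_i\subset J$, of radii $r_i\leq R/2$, and weights $p_i>0$ with sum $1$, such that:
\begin{enumerate}
\item[(a)] for some $q_i\in\N$, the centre of $J_i$ lies in $q_i^{-1}\Z^d$ and $\dist(q_i\Phi(z),\Z^n)<q_i^{-\tau}$ for all $z\in J_i$;
\item[(b)] $p_i\leq r_i^s$;
\item[(c)] if a ball of radius $r$ meets at least two of the $J_i$, then those it meets have total weight at most $C(r/R)^{d-1}$, where $C\geq1$ depends only on $d$.
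\end{enumerate}

Choose a rational number $x_0$, of denominator $b$, within $R/2$ of the first coordinate of the centre of $J$. Write $u=x-x_0$. Let $c>0$ be small in terms of $x_0$, and let $Q$ be large in terms of $c$ and $R$. Define
\[
\delta=cQ^{-\tau},\qquad\ell=(\delta/Q)^{1/(k+1)},\qquad\rho=(Q\delta^{k-1})^{-1/d}.
\]
As $Q\to\infty$ we have $\rho\to0$ and $\rho^d/\ell\asymp_cQ^{-\zeta}$. Let $\Sigma$ be the slab where $|u|\leq\ell$ and $y$ is within $R/2$ of the $y$-coordinate of the centre of $J$. Let $\nu$ be the normalized Lebesgue measure on $\Sigma$. With constants depending only on $d$,
\begin{equation}\label{eq:nu}
\nu(B(z,r))\asymp(r/R)^{d-1}\min(1,r/\ell),\qquad z\in\Sigma,\ r\leq R.
\end{equation}

Let $z=(x_0+u,y)\in\Sigma$. By Minkowski's linear forms theorem, there is a nonzero integer vector $(q,a_1,\dots,a_k,\ba')$ with $0\leq q\leq Q$ and
\[
|qu-a_1|\leq\rho,\qquad|qy-\ba'|\leq\rho,\qquad|qu^l+lu^{l-1}(a_1-qu)-a_l|\leq\delta\quad(2\leq l\leq k).
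\]
Since $\rho,\delta<1$, we have $q\geq1$. Put $u'=a_1/q$. Then
\[
|q(u')^l-a_l|\ll\delta+\rho^2/q\quad(2\leq l\leq k),\qquad
|q(u')^l|\ll Q\ell^{k+1}+\rho^2/q\quad(k<l\leq m+1).
\]
Both bounds are $O(cq^{-\tau})$, because $\tau<1$ and $\rho$ is small. Let $J_z$ be the closed ball with centre $(x_0+u',\ba'/q)$ and radius $r_z=\min(\rho/q,cq^{-1-\tau})$. At every point of $J_z$, the vector $q(u,y,u^2,\dots,u^{m+1})$ is within $O(cq^{-\tau})$ of $\Z^n$. For $l\leq m+1$, $b^{m+1}x^l$ is a polynomial in $u$ with integer coefficients depending only on $x_0$. So, if $c$ is small, $J_z$ satisfies (a) with the denominator $b^{m+1}q$.

Let $B_z$ be the open ball with centre $z$ and radius $4\rho/q$. It lies in $J$, and $J_z$ is within $2\rho/q$ of $z$. By compactness and Vitali's lemma, there are finitely many disjoint balls $B_i=B_{z_i}$ whose triples cover $\Sigma$. By \eqref{eq:nu}, $\sum_i\nu(B_i)\gg1$. Put $J_i=J_{z_i}$ and $p_i=\nu(B_i)/\sum_l\nu(B_l)$.

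Suppose that a ball $A$ of radius $r$ meets $J_i$ and another of the balls. Then $A$ is not contained in $B_i$, so the radius of $B_i$ is at most $4r$, and $B_i\subset7A$. As $\nu(7A)\ll(r/R)^{d-1}$, this gives (c).

Finally, \eqref{eq:nu} gives
\[
p_i\ll_{R,c}\min\bigl((\rho/q)^{d-1},\,Q^{-\zeta}q^{-d}\bigr),
\]
where $q$ is the integer attached to $z_i$. The first entry is $o((\rho/q)^s)$ as $Q\to\infty$, since $s<d-1$. The second is $o(q^{-(1+\tau)s})$, since $q\leq Q$, $\zeta>0$ and $(1+\tau)s<d+\zeta$. Both estimates are uniform in $q$. So (b) holds for large $Q$.

\emph{Step 2.} Start from the unit ball and iterate Step 1. We obtain a compact set $\mathcal K$ with a probability measure $\mu$, in which the mass of each ball is divided among its children according to the weights. By (b), every ball $J$ of the construction satisfies $\mu(J)\leq R^s$, where $R$ is its radius. In particular $\mu$ has no atoms.

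Let $A$ be a ball of radius $r$ with $\mu(A)>0$. There is a last level at which $A$ meets only one ball $J$. By (c),
\[
\mu(A)\leq R^s\min\bigl(1,C(r/R)^{d-1}\bigr)\leq Cr^s.
\]
The mass distribution principle gives $\dim\mathcal K\geq s$.

Let $z\in\mathcal K$. If the denominators in (a) of the balls containing $z$ are unbounded, then $\Phi(z)\in\cS(\tau)$. If they are bounded, then $z$ is a limit of rational points of bounded denominator. Then $\Phi(z)$ is rational, and again it lies in $\cS(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Apply Proposition~\ref{prop:cyl} with $k=\lceil m/2\rceil$, for which $m+mk-k^2=D_m$. We have
\[
\frac{n+1}{\tau+1}-m=\frac{d+1-m\tau}{1+\tau}.
\]
This is smaller than $d-1$ exactly when $\tau>2/(n-1)$. It is smaller than $(d+\zeta)/(1+\tau)$ exactly when $\tau(m+mk-k^2)>1$, that is, when $\tau>1/D_m$.
\end{proof}

\end{document}
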